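# Local Tests, Secret Sharing, and Nearly Tight Lower Bounds for Quantum Separability in the LOCC Norm

Claude

*Autonomous unpublished manuscript*

**Abstract**

Brandão, Christandl and Yard showed that one can decide in time $d^{O(\log d)}$ whether a given state on $\mathbb C^d\otimes\mathbb C^d$ is separable or at constant distance from every separable state in the one-way LOCC norm. We prove that this is optimal under the Exponential Time Hypothesis (ETH), up to a power of $\log\log d$ in the exponent. The lower bound holds even when one fixed pair of local measurements distinguishes the input almost perfectly from all separable states. Lower bounds of this order were known for optimizing over separable states, but they do not carry over to testing membership at constant distance.

The same reduction produces highly entangled states. Under ETH, distinguishing separable states from states with $g$ bits of squashed entanglement takes time $\exp(\log^2 d/g)$, again up to powers of $\log\log d$ in the exponent, and this matches the known algorithm. In particular, no polynomial time algorithm estimates squashed entanglement, entanglement cost, or regularized relative entropy of entanglement within additive error $\log d/(\log\log d)^{c}$, for an absolute constant $c$. Under Gap-ETH, additive error $o(\log d)$ is ruled out.

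# 1 Introduction

The separability problem asks whether a bipartite quantum state, given as an explicit matrix on $\mathbb C^d\otimes\mathbb C^d$, is a mixture of product states. In its *weak membership* form, the input is promised to be either separable or far from every separable state. The problem is NP-hard when "far" means inverse polynomial distance [Gur03, Gha10]. This says little about states whose entanglement is strong enough to be seen in a few runs of an experiment.

At constant distance, the known algorithms depend on the norm. (i) In the Euclidean norm there is a randomized polynomial time algorithm [Mal26]. (ii) In the one-way LOCC norm, Brandão, Christandl and Yard gave a $d^{O(\log d)}$ time algorithm [BCY11a, BCY11b]. This norm measures distinguishability by local operations and one-way classical communication. (iii) In the trace norm there is an algorithm that is subexponential in $d$ [JWX26]. We know of no published superpolynomial time lower bound in any of these settings. In particular, it has remained open whether the running time in (ii) can be made polynomial.

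We show that under ETH it cannot, and that the exponent $\log d$ is essentially correct. We also prove that large amounts of entanglement are hard to detect, with a nearly tight trade-off between the amount and the running time.

**Perspective.** In our hard instances, the entanglement is easy to observe once one knows what to measure. Each party measures its half of a single copy, with no communication or shared randomness, and the two outcomes are compared. The state almost always passes this test, and the test can even be computed efficiently. The difficulty lies in deciding whether some separable state passes it too.

## 1.1 Summary of results

Here are informal statements. The letter $c$ denotes an absolute constant.

- SEPARABILITY IN THE LOCC NORM (Corollary 12): Assume ETH and fix $\varepsilon\in(0,1)$. No algorithm running in time $\exp(O(\log^2 d/(\log\log d)^c))$ distinguishes separable states from states at one-way LOCC distance at least $\varepsilon$ from the separable set. Distances are normalized to lie in $[0,1]$.

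- DETECTING $g$ BITS OF ENTANGLEMENT (Corollary 13): Assume ETH and let $1\le g\le O(\log d/(\log\log d)^c)$. No algorithm running in time $\exp(O(\log^2d/(g(\log\log d)^c)))$ distinguishes separable states from states with at least $g$ bits of entanglement. This holds for squashed entanglement, entanglement cost, entanglement of formation, and the relative entropy of entanglement and its regularization.

- LINEAR ADDITIVE ERROR (Corollary 14): Assume Gap-ETH. For every $k$ there is an $\varepsilon>0$ such that none of these measures can be estimated within $\varepsilon\log d$ in time $O(d^k)$. All of them take values in $[0,\log d]$.

**Remark 1** (Other norms). The first result is proved for the distance defined by local measurements without communication. It therefore also holds for general LOCC, separable, PPT and unrestricted measurements. Our hard states equal their own partial transposes, so all the results hold for PPT inputs. □

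**Remark 2** (What remains open). The first result is tight up to the $\log\log d$ factors, and so is the second for squashed entanglement (Remark 3). We do not determine the dependence on $\varepsilon$ as $\varepsilon\to0$. For the trace norm [OQP], a large gap remains between our lower bound and the best algorithm. □

## 1.2 Our Techniques

A reduction to weak membership has to write down a separable state without knowing a decomposition of it. Our state is a mixture of vectors $\psi_y\otimes\psi_y$, where $y$ is a random solution of a constraint system of size $n$. The vector $\psi_y$ is a superposition of partial views of $y$, each of size at most $\ell$. So the state is a weighted moment matrix of $y$, and each entry depends only on the union of four views.

To make these moments computable, we encode a 3SAT formula by secret sharing. Each clause is checked by a constant number of parties, and a view sees at most one party per clause. Four views then reveal nothing about the satisfying assignment. The encoding combines Shamir sharing [Sha79], as used in secure computation [BGW88], with the consistency checks between parties of [IKOS07]. It can be seen as a restricted zero-knowledge PCP [KPT97]. The restriction on views is what keeps its size linear. The idea of using such a simulator to reduce to a consistency problem is due to Broadbent and Grilo [BG22], who applied it to local density matrices.

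For soundness we design a measurement with two properties. On $\psi_y$ it almost never reports a wrong label. On an *arbitrary* state, it is exponentially unlikely to avoid a prescribed large set of positions. Suppose a product state often gives compatible outcomes on the two sides. Then $O(n/\ell)$ outcomes from each side can be pieced together into a nearly satisfying assignment. This last step adapts Manurangsi's biclique counting argument [Man17], and gives soundness $\exp(-\Omega(\ell^2/n))$. The exponential decay is what yields the results on entanglement measures.

## 1.3 Related work on the hardness of separability

Most earlier work at constant accuracy concerns *optimization*: given a measurement operator $M$, estimate the maximum of $\mathrm{Tr}(M\sigma)$ over separable $\sigma$. Aaronson et al. [ABDFS09] verified 3SAT with about $\sqrt n$ short unentangled proofs. Harrow and Montanaro [HM13] reduced the number of proofs to two, which gives a quasipolynomial lower bound for optimization. Chen and Drucker [CD10] removed the entangled measurements from the protocol with many proofs.

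The closest result to ours is by Natarajan and Zhang [NZ23]. They achieved two proofs and local measurements simultaneously, and so showed that the *optimization* algorithm of [BCY11a] is essentially optimal. The test in Section 3 belongs to this line of work, and we do not claim its consequences for optimization as new. The general reduction from optimization to membership loses a factor $\mathrm{poly}(d)$ in accuracy (see [BCY11a]), so these results give no lower bound for membership at constant distance.

Unconditional limitations are known for semidefinite relaxations of the separable set [HNW19, GHR26]. The use of moment matrices of constraint systems to produce states that look separable appears in [HNW19]. These bounds do not apply to general algorithms. For entanglement measures, Huang [Hua14] proved NP-hardness at inverse polynomial accuracy.

## 1.4 Organization

Section 2 contains definitions and the known results that we use. Section 3 constructs and analyzes the local test for an abstract constraint system. Section 4 states the main reduction and derives the lower bounds from it. The reduction is proved in Section 5.

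# 2 Local tests and entanglement measures

Logarithms are to base 2. A state is *separable* if it is a convex combination of pure product states, and $\mathrm{Sep}$ denotes the set of such states. Input states are rational matrices of total size $\mathrm{poly}(d)$.

**Definition 1** (Local test). *A local test is an operator*
$$M=\sum_{(\omega,\omega')\in R}A_\omega\otimes B_{\omega'},$$
*where $\{A_\omega\}$ and $\{B_{\omega'}\}$ are POVMs and $R$ is a set of accepted pairs of outcomes.*

For a class $\mathsf M$ of acceptance operators, let
$$\mathrm{dist}_{\mathsf M}(\rho)=\min_{\sigma\in\mathrm{Sep}}\ \sup_{M\in\mathsf M}\ \mathrm{Tr}\big(M(\rho-\sigma)\big).$$
This is half the distance in the norm associated with $\mathsf M$. Every local test can be implemented by one-way LOCC.

**Definition 2** (Witnessed state). *A state $\rho$ is $h$-witnessed if there is a local test $M$ with $\mathrm{Tr}(M\rho)\ge1-2^{-h}$ and $\mathrm{Tr}(M\sigma)\le 2^{-h}$ for all $\sigma\in\mathrm{Sep}$.*

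Enlarging the local spaces preserves this property, since the new dimensions can be given an outcome that is always rejected.

We write $E_{sq}$, $E_C$, $E_F$, $E_R$ and $E_R^\infty$ for squashed entanglement, entanglement cost, entanglement of formation, relative entropy of entanglement, and its regularization. All five vanish on $\mathrm{Sep}$. For our lower bounds we need only one further fact about them. Define
$$E_{\to}(\rho)=\inf_{\sigma\in\mathrm{Sep}}\ \sup_{\mathcal M}\ \mathrm{KL}\big(\mathcal M(\rho)\,\|\,\mathcal M(\sigma)\big),$$
where $\mathcal M$ ranges over one-way LOCC measurements and $\mathcal M(\rho)$ is the distribution of outcomes.

**Theorem 3** ([CW04, Pia09, LW14]). *For every bipartite state,*
$$E_F\ge E_C\ge E_{sq}\ge\tfrac12E_\to\qquad\text{and}\qquad E_R\ge E_R^\infty\ge E_\to .$$

We now turn to the complexity assumptions. A *$\Delta$-formula* is a CNF formula with at most three literals per clause, in which each variable occurs in at most $\Delta$ clauses. It is *$\eta$-unsatisfiable* if every assignment violates at least an $\eta$ fraction of its clauses. By the sparsification lemma, ETH implies that 3SAT with $m$ clauses has no $2^{o(m)}$ time algorithm [IPZ01]. We use Dinur's PCP theorem, followed by the standard reduction to bounded occurrence.

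**Theorem 4** ([Din07, PY91]). *There are constants $a,\Delta,\eta>0$ and a polynomial time map from 3SAT formulas with $m$ clauses to $\Delta$-formulas with $n$ clauses, where $m\le n=O(m\log^a m)$. It sends satisfiable formulas to satisfiable ones, and unsatisfiable formulas to $\eta$-unsatisfiable ones.*

The inequality $n\ge m$ can be ensured by taking disjoint copies.

We use Gap-ETH [Din16, MR17] in its bounded occurrence form. It asserts that for some $\Delta,\eta,\varepsilon_0>0$, no $O(2^{\varepsilon_0n})$ time algorithm distinguishes satisfiable from $\eta$-unsatisfiable $\Delta$-formulas with $n$ clauses.

# 3 Case Study: Testing a Conflict System with Local Measurements

In this section we set aside the problem of computing the state, and construct the test that will witness its entanglement.

## 3.1 Conflict systems and their states

**Definition 5** (Conflict system). *An $(n,K,q)$ conflict system has $n$ disjoint groups of $K$ nodes each. Every node $u$ has a label set $\Sigma_u$ with $1\le|\Sigma_u|\le q$. There is a symmetric, irreflexive conflict relation on labeled nodes $(u,a)$, under which different labels of the same node always conflict.*

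*A set of labeled nodes is consistent if no two of its members conflict. A solution is a consistent set that labels every node. The system is $\eta$-unsatisfiable if, for every consistent set, at least $\eta n$ groups contain an unlabeled node.*

A *pattern* is a set of labeled nodes with at most one member from each group. It need not be consistent. Give each group a register whose orthonormal basis consists of $|\bot\rangle$ and the vectors $|u,a\rangle$ for the labeled nodes of that group. The tensor product $\mathcal F$ of the $n$ registers has a basis $|\alpha\rangle$ indexed by patterns, where $\bot$ marks an unused group.

Fix an integer $1\le\ell\le n$. Each party will hold the subspace
$$\mathcal H=\mathrm{span}\{|\alpha\rangle:|\alpha|\le\ell\}\subseteq\mathcal F .$$
Its dimension $d$ satisfies
$$\max\{n,2^\ell\}\le d\le (eKqn/\ell)^\ell .\tag{1}$$

Let $\lambda=1/\lceil\sqrt{2Kn/\ell}\,\rceil$, so that $\lambda$ is rational and
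$$\frac{\ell}{8Kn}\le\lambda^2\le\frac{\ell}{2Kn}.\tag{2}$$
To a solution $y$ we associate the unit vector
$$|\psi_y\rangle=\frac1{\sqrt Z}\sum_{\substack{\text{patterns }\alpha\subseteq y\\|\alpha|\le\ell}}\lambda^{|\alpha|}|\alpha\rangle,\qquad Z=\sum_{j=0}^{\ell}\binom nj(K\lambda^2)^j .\tag{3}$$
The normalization $Z$ does not depend on $y$.

## 3.2 Main theorem on the test

**Theorem 6.** *For all $K,q$ and $\eta\in(0,1]$ there is a $c_1>0$ with the following property. Given an $(n,K,q)$ conflict system and an integer $1\le\ell\le\eta n/4$, one can compute in time $\mathrm{poly}(d)$ a local test $M$ on $\mathcal H\otimes\mathcal H$, with rational entries, such that:*

1. *For every solution $y$, the test accepts $|\psi_y\rangle\otimes|\psi_y\rangle$ with probability at least $1-4e^{-\ell/12}$.*
2. *If the system is $\eta$-unsatisfiable, then $\mathrm{Tr}(M\sigma)\le e^{-c_1\ell^2/n}$ for all $\sigma\in\mathrm{Sep}$.*

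The rest of this section proves the theorem.

## 3.3 The measurement

We first define a POVM on one register. Let $\gamma=1/(Kq(q+2))$. For each node $u$ of the group and each $a\in\Sigma_u$, put
$$|w_u\rangle=\lambda|\bot\rangle-\sum_{b\in\Sigma_u}|u,b\rangle,\qquad F_{u,a}=\gamma\Big(|u,a\rangle\langle u,a|+|w_u\rangle\langle w_u|\Big).$$
There are at most $Kq$ operators $F_{u,a}$. Each is positive semidefinite with trace at most $\gamma(q+2)$, so their sum is at most $I$. We complete them to a POVM with a blank outcome $F_\bot=I-\sum_{u,a}F_{u,a}$.

Each party regards its state as a state on $\mathcal F$ and applies this POVM to every register. The non-blank outcomes form a pattern. Call two patterns $\omega,\omega'$ *compatible* if no member of $\omega$ conflicts with a member of $\omega'$. **The test accepts if the two outcomes are compatible and both have size at most $\ell$.**

This is a local test, whose POVM elements are the compressions to $\mathcal H$ of tensor products of the operators $F$. At most $d^2$ pairs of outcomes are accepted, and each matrix entry of a POVM element is a product of $n\le d$ explicit rationals. So $M$ can be computed exactly in time $\mathrm{poly}(d)$.

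The purpose of $|w_u\rangle$ is to make an empty register report the node $u$ with noticeable probability. Most registers of a state in $\mathcal H$ are empty, so no such state can avoid a large set of nodes.

**Lemma 7** (Coverage). *Let $\delta=\gamma\lambda^2/(q+1)$, and let $U$ be a set of at least $\ell$ nodes from distinct groups. For every state on $\mathcal H$, the probability that the outcome labels no node of $U$ is at most $(1-\delta)^{|U|-\ell}$.*

*Proof.* The identity $\lambda|\bot\rangle=|w_u\rangle+\sum_a|u,a\rangle$ has at most $q+1$ terms on the right. By Cauchy–Schwarz,
$$\lambda^2|\bot\rangle\langle\bot|\ \preceq\ (q+1)\Big(|w_u\rangle\langle w_u|+\sum_a|u,a\rangle\langle u,a|\Big)\ \preceq\ \frac{q+1}{\gamma}\sum_aF_{u,a}.$$
Hence the operator for the event that $u$ is not reported satisfies
$$0\preceq I-\sum_aF_{u,a}\preceq I-\delta|\bot\rangle\langle\bot| .$$
Tensor products preserve inequalities between positive semidefinite operators. So the operator for avoiding all of $U$ is at most $\bigotimes_{u\in U}(I-\delta|\bot\rangle\langle\bot|)$, with the identity on the other registers.

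This last operator is diagonal in the pattern basis. A pattern of size at most $\ell$ leaves at least $|U|-\ell$ of the registers of $U$ empty, so its diagonal entry is at most $(1-\delta)^{|U|-\ell}$. □

## 3.4 Completeness

If $X$ is a sum of independent Bernoulli variables with $\mathbb E X\le\ell/2$, then
$$\Pr[X>\ell]\le 2^{-\ell}\,\mathbb E\,2^X\le 2^{-\ell}e^{\ell/2}\le e^{-\ell/6}.\tag{4}$$

*Proof of Theorem 6, item 1.* Write $y_u$ for the label of $u$ in $y$. Consider the product vector $|\Phi\rangle=\bigotimes_G|\phi_G\rangle\in\mathcal F$, where for each group $G$
$$|\phi_G\rangle=\frac{1}{\sqrt{1+K\lambda^2}}\Big(|\bot\rangle+\lambda\sum_{u\in G}|u,y_u\rangle\Big).$$
For $u\in G$ we have $\langle w_u|\phi_G\rangle=0$. So on $|\Phi\rangle$, the outcome $(u,a)$ can occur only if $a=y_u$. Since $y$ is consistent, any two outcomes are compatible.

The registers give independent outcomes, and each is non-blank with probability at most $\gamma K\lambda^2\le\ell/(2n)$. By (4), the test accepts $|\Phi\rangle\otimes|\Phi\rangle$ with probability at least $1-2e^{-\ell/6}$.

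Now $|\psi_y\rangle$ is the normalized projection of $|\Phi\rangle$ onto $\mathcal H$. If $|\Phi\rangle$ is measured in the pattern basis, each register is independently nonempty with probability at most $K\lambda^2\le\ell/(2n)$. So (4) gives $|\langle\psi_y|\Phi\rangle|^2\ge1-e^{-\ell/6}$. Replacing $|\Phi\rangle$ by $|\psi_y\rangle$ on one side therefore changes any probability by at most $e^{-\ell/12}$. After doing so on both sides, the rejection probability is at most $2e^{-\ell/6}+2e^{-\ell/12}\le4e^{-\ell/12}$. □

## 3.5 Soundness

Assume that the system is $\eta$-unsatisfiable. By convexity it is enough to consider a product state, for which the outcomes $\omega,\omega'$ are independent. Let $P$ be the probability that they are compatible. The acceptance probability is at most $P$.

Draw independent copies $\omega_1,\dots,\omega_t$ of $\omega$ and $\omega'_1,\dots,\omega'_t$ of $\omega'$. Let $\mathcal E$ be the event that all $t^2$ pairs $(\omega_i,\omega'_j)$ are compatible. We bound its probability from both sides.

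**Claim 8.** $\Pr[\mathcal E]\ge P^{t^2}$.

*Proof.* Let $\chi$ be the indicator of compatibility. Two applications of Jensen's inequality give
$$\Pr[\mathcal E]=\mathbb E_{\omega_1,\dots,\omega_t}\Big[\Big(\mathbb E_{\omega'}\prod_i\chi(\omega_i,\omega')\Big)^t\Big]\ \ge\ \Big(\mathbb E_{\omega'}\big[(\mathbb E_\omega\chi(\omega,\omega'))^t\big]\Big)^t\ \ge\ P^{t^2}.\qquad\square$$

**Claim 9.** $\Pr[\mathcal E]\le2(K+1)^ne^{-t\delta\eta n/4}$.

*Proof.* Suppose $\mathcal E$ holds, and let $A=\bigcup_i\omega_i$ and $B=\bigcup_j\omega'_j$. No member of $A$ conflicts with a member of $B$. This has two consequences: the set $A\cap B$ is consistent, and every node that is labeled in both $A$ and $B$ is labeled in $A\cap B$.

So at least $\eta n$ groups contain a node that is unlabeled in $A$ or unlabeled in $B$. Hence there is a set $U$ of at least $\eta n/2$ nodes from distinct groups that is avoided by all $t$ samples of one party.

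There are two choices of party and at most $(K+1)^n$ choices of $U$. For each choice, Lemma 7 and $\ell\le\eta n/4$ bound the probability by $(1-\delta)^{t\eta n/4}$. A union bound finishes the proof. □

*Proof of Theorem 6, item 2.* Put $b=\delta\eta/4\le1$ and $L=\ln(2K+2)\ge1$. Take $t=\lceil2L/b\rceil\le3L/b$. The two claims give
$$P^{t^2}\le e^{Ln-tbn}\le e^{-tbn/2}.$$
Therefore $P\le e^{-bn/(2t)}\le e^{-b^2n/(6L)}$. By (2), $b\ge\frac{\gamma\eta}{32K(q+1)}\cdot\frac\ell n$, which gives the stated bound. □

# 4 Lower Bounds for Separability and Entanglement Measures

All our lower bounds come from one reduction, whose proof is deferred to Section 5.

**Theorem 10** (Main technical theorem). *For all $\Delta\ge1$ and $\eta\in(0,1]$ there are a constant $C_0$ and a deterministic algorithm with the following behavior. Its input is a $\Delta$-formula with $n$ clauses and an integer $1\le h\le n/C_0$. It runs in time $\mathrm{poly}(d)$ for some $d$ with*
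$$\log d\le C_0\sqrt{nh}\,\log(n/h).$$
*It either reports correctly that the formula is unsatisfiable, or outputs a state $\rho$ on $\mathbb C^d\otimes\mathbb C^d$ such that:*

1. *If the formula is satisfiable, then $\rho$ is separable.*
2. *If the formula is $\eta$-unsatisfiable, then $\rho$ is $h$-witnessed.*
3. *$\rho$ equals its partial transpose.*

## 4.1 Witnessed states

In the statements below each party has $D$ qubits, so the local dimension is $2^D$. Set $c=a+3$, with $a$ as in Theorem 4. Call a positive integer function $h(D)$ *admissible* if it is computable in time $2^{O(D)}$, is nondecreasing for large $D$, and satisfies $h(D)=O(D/\log^cD)$.

**Theorem 11.** *Assume ETH and let $h$ be admissible. No algorithm distinguishes separable states from $h(D)$-witnessed states in time*
$$2^{O\left(D^2/(h(D)\log^cD)\right)}.$$

*Proof.* Suppose such an algorithm exists. Given a 3SAT formula with $m$ clauses, where $m$ is large, apply Theorem 4 to get a formula with $n$ clauses. Let $D$ be the least positive integer with
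$$D^2\ge C_0^2\,h(D)\,n\log^2n,$$
and write $h=h(D)$. Such a $D$ exists because $h(D)=o(D^2)$. It satisfies $D\ge\sqrt n$, so $\log D\ge\frac12\log n$.

By minimality and monotonicity, $(D-1)^2<C_0^2hn\log^2n$. Hence
$$\frac{D^2}h=O(n\log^2n)\qquad\text{and}\qquad D=\frac{D^2}{h}\cdot\frac hD=O(n\log^{2-c}n).$$
In particular $h=o(n)$, so Theorem 10 applies.

If the reduction reports that the formula is unsatisfiable, we are done. Otherwise it returns a state with $\log d\le C_0\sqrt{nh}\log n\le D$. We pad this state to $D$ qubits per party and run the assumed algorithm, which then decides satisfiability.

The reduction takes time $2^{O(D)}$, so the total time is $2^{O(n\log^{2-c}n)}$. Since $m\le n=O(m\log^am)$ and $c=a+3$, this is $2^{O(m/\log m)}$, contradicting ETH. □

## 4.2 Weak membership

**Corollary 12** (Separability in the LOCC norm). *Assume ETH. Fix $\varepsilon\in(0,1)$ and a class $\mathsf M$ that contains all local tests, such as one-way LOCC. No algorithm distinguishes $\rho\in\mathrm{Sep}$ from $\mathrm{dist}_{\mathsf M}(\rho)\ge\varepsilon$ in time $2^{O(D^2/\log^cD)}$.*

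*Proof.* An $h$-witnessed state has $\mathrm{dist}_{\mathsf M}(\rho)\ge1-2^{1-h}$. Apply Theorem 11 with a constant $h$ for which this is at least $\varepsilon$. □

For one-way LOCC, the algorithm of [BCY11a, BCY11b] solves this problem in time $2^{O(D^2)}$.

## 4.3 Entanglement measures

Let $E$ be any of $E_{sq},E_C,E_F,E_R,E_R^\infty$. Suppose $\rho$ is $h$-witnessed by $M$. Put $p=\mathrm{Tr}(M\rho)$, and let $s=\mathrm{Tr}(M\sigma)$ for a separable $\sigma$. The relative entropy between the two distributions on {accept, reject} is at least
$$p\log(1/s)-1\ \ge\ (1-2^{-h})h-1\ \ge\ h-2 .$$
Thus $E_\to(\rho)\ge h-2$, and Theorem 3 gives
$$E(\rho)\ge h/2-1.\tag{5}$$

**Corollary 13** (Detecting $g$ bits of entanglement). *Assume ETH and let $g$ be admissible. No algorithm distinguishes $\rho\in\mathrm{Sep}$ from $E(\rho)\ge g(D)$ in time $2^{O(D^2/(g(D)\log^cD))}$. In particular, no polynomial time algorithm estimates $E$ within additive error $D/\log^cD$.*

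*Proof.* Use (5) and Theorem 11 with $h=2g+2$. For the last statement, take $g(D)=\lceil3D/\log^cD\rceil$ for large $D$. The excluded running time is then $2^{O(D)}$. □

**Corollary 14** (Linear additive error). *Assume Gap-ETH. For every $k\ge1$ there is an $\varepsilon>0$ such that no $O(2^{kD})$ time algorithm estimates $E$ within additive error $\varepsilon D$.*

*Proof.* Apply Theorem 10 directly to the Gap-ETH instance, with $h=\lfloor\theta n\rfloor$ for a small constant $\theta\le1/C_0$. For large $n$ the state fits into $D=\lceil C_0\sqrt\theta\log(2/\theta)\,n\rceil$ qubits per party. The reduction and the estimation together take time $2^{O(kD)}$. We choose $\theta$ small enough that this is $O(2^{\varepsilon_0n})$.

Now choose $\varepsilon>0$ so that $h/2-1>2\varepsilon D$ for large $n$. By (5), an estimate within $\varepsilon D$ separates the satisfiable case from the $\eta$-unsatisfiable case. □

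**Remark 3** (The matching algorithm). For $E_{sq}$, Corollary 13 is tight up to the factor $\log^cD$, by the argument of [BCY11a]. Let $1\le g\le D$ and $k=\lceil2D/g\rceil$. Separable states are $k$-extendible, and $k$-extendible states have $E_{sq}\le D/k\le g/2$ by monogamy [KW04]. A semidefinite program computes the trace distance to the $k$-extendible states to accuracy $2^{-D}$ in time $2^{O(kD)}=2^{O(D^2/g)}$. This accuracy suffices for large $D$, by the continuity of $E_{sq}$ [CW04, AF04]. □

# 5 The Main Reduction and Its Analysis

We now prove Theorem 10. We first turn the formula into a conflict system that has a random solution with known marginals, and then assemble these marginals into a state.

## 5.1 A conflict system from secret sharing

Let $\tau=4\Delta$ and $K=3\tau+1$, and fix a prime field $\mathbb F$ with more than $K$ elements. Linear algebra provides the following two objects.

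- There are vectors $H_1,\dots,H_K\in\mathbb F^{K-\tau-1}$ such that $\sum_is_iH_i=0$ if and only if $(s_1,\dots,s_K)=(f(1),\dots,f(K))$ for a polynomial $f$ of degree at most $\tau$.
- There are scalars $\nu_1,\dots,\nu_K$ such that $f(0)=\sum_i\nu_if(i)$ for every polynomial $f$ of degree at most $3\tau$.

Let $C$ be a clause with variable set $V(C)$. Define the polynomial $Q_C(x)$ as the product, over the literals of $C$, of $x_v-1$ for a positive literal and $x_v$ for a negative one. It has degree at most 3, and it vanishes on Boolean assignments that satisfy $C$. Conversely, suppose $Q_C(x)=0$ for an $\mathbb F$-valued assignment $x$. Then $C$ is satisfied by the Boolean assignment that replaces every value outside $\{0,1\}$ by $0$.

For $i\in[K]$ and $s\in\mathbb F^{V(C)}$, define
$$z_{C,i}(s)=\Big((s_vH_i)_{v\in V(C)},\ \nu_iQ_C(s)\Big)\in W_C,\qquad W_C=\mathbb F^{|V(C)|(K-\tau-1)+1}.$$

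**Observation 15.** *Let $s^1,\dots,s^K\in\mathbb F^{V(C)}$. Then $\sum_iz_{C,i}(s^i)=0$ if and only if there are polynomials $f=(f_v)_{v\in V(C)}$ of degree at most $\tau$ with $s^i=f(i)$ for all $i$ and $Q_C(f(0))=0$.*

*Proof.* All coordinates but the last vanish exactly when polynomials of degree at most $\tau$ interpolate the values. In that case $Q_C\circ f$ has degree at most $3\tau$, so the last coordinate equals $Q_C(f(0))$. □

The conflict system has one group for each clause $C$, with nodes $(C,1),\dots,(C,K)$. A label of $(C,i)$ consists of *shares* $s\in\mathbb F^{V(C)}$ and *messages* $r_j\in W_C$ for $j\in[K]\setminus\{i\}$, subject to
$$\sum_{j\ne i}r_j=z_{C,i}(s).\tag{6}$$
Each label set is nonempty, and its size is bounded by a constant $q=q(\Delta)$. A label $(s,r)$ of $(C,i)$ conflicts with a label $(s',r')$ of $(C',i')$ in exactly these cases:

- **(a)** The nodes are equal and the labels differ.
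- **(b)** $i=i'$, and $s_v\ne s'_v$ for some $v\in V(C)\cap V(C')$.
- **(c)** $C=C'$, $i\ne i'$, and $r_{i'}+r'_i\ne0$.

**Lemma 16.** *If the formula is $\eta$-unsatisfiable, then so is the conflict system.*

*Proof.* Take a consistent set, and call a clause *complete* if all $K$ of its nodes are labeled. Sum (6) over the nodes of a complete clause $C$. By (c) the messages cancel in pairs, so Observation 15 gives polynomials $(f_v)_{v\in V(C)}$ with $Q_C(f(0))=0$.

By (b), the polynomial $f_v$ is the same in all complete clauses that contain $v$. So the values $f_v(0)$ yield one Boolean assignment that satisfies every complete clause. At least $\eta n$ clauses are therefore incomplete. □

## 5.2 Marginals of a random solution

Call a set $S$ of nodes *sparse* if it has at most four nodes in each group. Let $N_S$ be the number of consistent labelings of $S$.

**Lemma 17.** *If the formula is satisfiable, there is a distribution on solutions whose restriction to every sparse set $S$ is uniform on the $N_S$ consistent labelings of $S$.*

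*Proof.* We use one elementary fact. Let $J$ be a nonempty finite set, and let $(z_j)_{j\in J}$ be vectors with sum zero. Then there is an array $(r_{jk})_{j\ne k}$ with $r_{jk}=-r_{kj}$ and row sums $z_j$. To see this, fix $j_0\in J$, put $r_{jj_0}=z_j$ and $r_{j_0j}=-z_j$ for $j\ne j_0$, and set the other entries to zero.

*The distribution.* Let $x$ be a satisfying assignment. Independently for each variable $v$, choose a uniformly random polynomial $f_v$ of degree at most $\tau$ with $f_v(0)=x_v$.

For a clause $C$, let $s^i=(f_v(i))_{v\in V(C)}$ and $z_i=z_{C,i}(s^i)$. By Observation 15, $\sum_iz_i=0$. So the antisymmetric arrays $(r_{ij})_{i\ne j}$ over $W_C$ with row sums $z_i$ form a nonempty affine space $\mathcal R_C$. Choose a uniform element of $\mathcal R_C$, independently for each clause. Give the node $(C,i)$ the label $(s^i,(r_{ij})_{j\ne i})$. The result is a solution.

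*The shares on $S$.* Call a pair $(v,i)$ *visible* if $(C,i)\in S$ for some clause $C$ containing $v$. Each variable lies in at most $4\Delta=\tau$ visible pairs. The values of $f_v$ at up to $\tau$ distinct nonzero points are independent and uniform. Hence all the visible shares $f_v(i)$ are independent and uniform.

*The messages on $S$.* Condition on all the polynomials. Fix a clause $C$, and let $I=\{i:(C,i)\in S\}$ and $J=[K]\setminus I$. The set $J$ is nonempty because $K>4$.

Let $\mathcal R_{C,I}$ be the affine space of partial arrays $(r_{ij})_{i\in I,\,j\ne i}$ that have row sums $z_i$ and are antisymmetric within $I$. It depends only on the visible shares. It is nonempty for every value of these shares, since each row sum can be placed in one fixed column from $J$. The shares affect only the right-hand sides of its defining equations, so its size does not depend on them.

We claim that the restriction map $\mathcal R_C\to\mathcal R_{C,I}$ is onto. Given a partial array, set $r_{ji}=-r_{ij}$ for $i\in I$ and $j\in J$. It remains to find an antisymmetric array on $J$ with row sums $z_j+\sum_{i\in I}r_{ij}$. By antisymmetry within $I$, these row sums add up to
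$$\sum_{j\in J}z_j+\sum_{i\in I}\sum_{j\in J}r_{ij}=\sum_{j\in J}z_j+\sum_{i\in I}z_i=0 .$$
So the array exists by the fact above, and the claim follows.

A surjective affine map sends the uniform distribution to the uniform distribution. The messages on $S$ are therefore uniform on $\prod_C\mathcal R_{C,I}$.

Finally, a consistent labeling of $S$ is exactly a choice of visible shares together with an element of this product. The shares are uniform, and the size of the product does not depend on them. So all consistent labelings are equally likely. □

## 5.3 Constructing the state

Let $T$ be a set of labeled nodes whose underlying node set $S$ is sparse. Put $\mu(T)=1/N_S$ if $T$ is consistent, and $\mu(T)=0$ otherwise. This definition does not refer to a satisfying assignment.

The union of any four patterns has a sparse node set. So we can define a matrix $\rho$ on $\mathcal H\otimes\mathcal H$ by
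$$\langle\alpha,\beta|\,\rho\,|\alpha',\beta'\rangle=\frac{\lambda^{|\alpha|+|\beta|+|\alpha'|+|\beta'|}}{Z^2}\ \mu(\alpha\cup\beta\cup\alpha'\cup\beta').\tag{7}$$

Let $c_1$ be the constant from Theorem 6, and fix an integer $C_1\ge36$ with $c_1C_1^2\ge\ln2$.

---

**Algorithm 1** Reduction to separability.

**Input:** A $\Delta$-formula with $n$ clauses and an integer $1\le h\le n/C_0$.

**Output:** A state $\rho$, or the answer "unsatisfiable".

**Procedure:**

1. Build the conflict system of Section 5.1, and set $\ell=\lceil C_1\sqrt{nh}\,\rceil$.
2. Compute the test $M$ of Theorem 6 and the matrix $\rho$ of (7).
3. If $\rho\succeq0$, $\mathrm{Tr}\,\rho=1$ and $\mathrm{Tr}(M\rho)\ge1-2^{-h}$, output $\rho$. Otherwise answer "unsatisfiable".

---

*Proof of Theorem 10.*

*Parameters.* We have $\sqrt{nh}\le\ell\le2C_1\sqrt{nh}$. If $C_0$ is large enough, then $h\le n/C_0$ implies $\ell\le\eta n/4$, and (1) gives
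$$\log d\le2C_1\sqrt{nh}\,\log\big(eKq\sqrt{n/h}\big)\le C_0\sqrt{nh}\,\log(n/h).$$
Also $\ell\ge36h$ and $\ell^2/n\ge C_1^2h$. Therefore
$$4e^{-\ell/12}\le2^{-h}\qquad\text{and}\qquad e^{-c_1\ell^2/n}\le2^{-h}.\tag{8}$$

*Running time.* Each node set $S$ arising in (7) has at most $4\ell$ nodes. So $N_S$ can be found by trying at most $q^{4\ell}$ labelings, which is $\mathrm{poly}(d)$ by (1). The entries of $\rho$ and $M$ are rationals of polynomial size. The checks in step 3 can be done exactly in polynomial time, using symmetric Gaussian elimination for $\rho\succeq0$.

*Satisfiable formulas.* Draw $y$ from the distribution of Lemma 17. If $T$ is a union of four patterns, then $\Pr[T\subseteq y]=\mu(T)$. Comparing (3) with (7) gives
$$\rho=\mathbb E_y\big[\,|\psi_y\rangle\langle\psi_y|\otimes|\psi_y\rangle\langle\psi_y|\,\big].$$
So $\rho$ is a separable state. By item 1 of Theorem 6 and (8), it passes all the checks in step 3. This proves item 1. It also shows that the answer "unsatisfiable" is always correct.

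*$\eta$-unsatisfiable formulas.* Suppose the algorithm outputs $\rho$. By step 3, it is a state with $\mathrm{Tr}(M\rho)\ge1-2^{-h}$. By Lemma 16, item 2 of Theorem 6 and (8), every separable $\sigma$ has $\mathrm{Tr}(M\sigma)\le2^{-h}$. So $\rho$ is $h$-witnessed, which proves item 2.

Item 3 holds because (7) is unchanged when $\beta$ and $\beta'$ are exchanged. □
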